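\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Exotic Four-Manifolds and Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does positive Ricci curvature single out one smooth structure on a closed topological $4$-manifold? We show that it does not. For every $k\geq 5$ we produce two closed $4$-manifolds with $\Ric>0$, fundamental group $\dZ/2$ and Euler characteristic $k$ which are homeomorphic but not diffeomorphic. The examples are nonorientable.

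The proof has two ingredients. One is a Ricci positive metric on the $3$-sphere with arbitrarily many round and almost totally geodesic holes, all preserved by one reflection. The other adapts the equivariant twisting of Bru\`e, Naber and Semola, and converts this reflection into the antipodal map near each hole. There are two homotopically distinct ways to do so. Both are compatible with $\Ric>0$, and the choices made determine the $\Pin^+$ bordism class of the resulting manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

How much a Ricci positive metric knows about the underlying smooth structure depends on the dimension. Up to dimension three smooth structures are unique, and by Hamilton \cite{Hamilton} a closed $3$-manifold with $\Ric>0$ is a spherical space form. From dimension five on there are many homeomorphic and non-diffeomorphic pairs with $\Ric>0$. These include homotopy real projective spaces of dimension five \cite{GroveZiller} and the exotic spheres which bound parallelizable manifolds \cite{Wraith}.

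In dimension four there is a good supply of Ricci positive manifolds. Sha and Yang \cite{ShaYang91,ShaYang93} constructed such metrics on all connected sums of copies of $S^2\times S^2$ and $\pm\CP^2$, and related examples are due to Anderson \cite{Anderson}. Perelman \cite{Perelman} found noncollapsed metrics on $\#_k\CP^2$. His gluing method was developed further by Burdick \cite{Burdick} and Reiser \cite{Reiser}. To the best of our knowledge, however, no topological $4$-manifold has been known to carry two different smooth structures with $\Ric>0$.

One reason is that the usual tools for detecting exotic structures are of little use here. If $b^+>1$, positive scalar curvature already forces the Seiberg--Witten invariants to vanish \cite{Witten}. For nonorientable manifolds there is a second source of exotic structures, which goes back to Cappell and Shaneson \cite{CappellShaneson} and Kreck \cite{Kreck}. These are detected by the group $\Omega_4^{\Pin^+}\cong\dZ/16$, see Stolz \cite{Stolz} and Kirby and Taylor \cite{KirbyTaylor}. Hambleton, Kreck and Teichner \cite{HKT} classified the nonorientable $4$-manifolds with fundamental group $\dZ/2$ up to homeomorphism. Their models are sums of copies of $\RP^4$ along orientation reversing circles, and exotic pairs among such sums have been studied by Torres \cite{Torres} and by Bais and Torres \cite{BaisTorres}. Circle sums have positive scalar curvature by the surgery theorem of Gromov and Lawson \cite{GromovLawson}, but that theorem gives no control on the Ricci tensor.

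The method we use comes from a different problem. In their counterexample to the Milnor conjecture, Bru\`e, Naber and Semola \cite{BNS} had to glue spaces whose group actions do not match along the boundary. They changed the action gradually, through a family of Ricci positive metrics, at the price of gluing by a nontrivial mapping class. They then inserted many copies of the twisted space into a model space. Wu and Yan \cite{WuYan} brought such constructions down to dimension four, using the mapping torus of a $3$-ball with two holes and an interpolation of the holonomy. In both papers the twist serves to control the fundamental group. Our observation is that in dimension four the homotopy class of the twist controls the smooth structure.

\subsection{Main Results on Smooth Structures}

Closed manifolds are understood to be connected. Two closed $4$-manifolds are \emph{stably diffeomorphic} if they become diffeomorphic after connected sum with suitable numbers of copies of $S^2\times S^2$.

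\begin{theorem}[Exotic Smooth Structures with Positive Ricci Curvature]\label{t:main}
For every integer $k\geq 5$ there are closed Riemannian $4$-manifolds $M$ and $M'$ with $\Ric>0$ which are homeomorphic but not diffeomorphic, and not even stably diffeomorphic. They are nonorientable, with $\pi_1=\dZ/2$ and $\chi=k$, and both universal covers are diffeomorphic to $\#_{k-1}(S^2\times S^2)$.
\end{theorem}

\begin{remark}
For $k=5$ the two manifolds are made of the same six pieces, and they differ by a Gluck twist in a single gluing map. The construction also gives a Ricci positive exotic $\RP^4\#\,\#_j(S^2\times S^2)$ for every $j\geq 3$.
\end{remark}

Passing to the universal covers gives the following.

\begin{corollary}[Exotic Free Involutions]\label{c:involutions}
For every $j\geq 4$ the manifold $\#_j(S^2\times S^2)$ has two smooth free involutions which are topologically conjugate but not smoothly conjugate, and each of which preserves a metric with $\Ric>0$.
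\end{corollary}

In fact we reach every homeomorphism type and every stable diffeomorphism type in the class to which the examples belong. This is an analogue, for that class, of the theorem of Sha and Yang.

\begin{theorem}[Realization]\label{t:realization}
Let $X$ be a closed smooth nonorientable $4$-manifold with $\pi_1(X)=\dZ/2$ and spin universal cover. Then $X$ is homeomorphic to a manifold with $\Ric>0$, and $X$ is stably diffeomorphic to a manifold with $\Ric>0$. If $\chi(X)\geq 8$, a single manifold has both properties.
\end{theorem}

The manifolds we construct are the circle sums of \cite{HKT}, and we rely on the known classification to compare them. Our contribution is the Ricci positive metrics.

Nonorientability is essential for the method, since homeomorphic closed orientable $4$-manifolds are always stably diffeomorphic \cite{Gompf}. We do not address the following two problems.

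\begin{question}
Are there closed \emph{orientable} $4$-manifolds with $\Ric>0$ which are homeomorphic but not diffeomorphic?
\end{question}

\begin{question}
Can the bound $\chi\geq 5$ be lowered? In particular, does an exotic $\RP^4$ admit a metric with $\Ric>0$?
\end{question}

\section{Geometric and Topological Outline for Theorem \ref{t:main}}\label{s:outline}

We first define the manifolds, with no reference to curvature. We then explain how the metrics on the pieces will fit together.

\subsection{Topological Outline}\label{ss:topology}

Let $R_\theta\in SO(3)$ be the rotation by the angle $\theta$ about the third axis, and let $\rho=\mathrm{diag}(1,1,-1)$. These matrices commute, and
\begin{equation}\label{e:two_paths}
\rho R_{\pi}=\rho R_{-\pi}=-I\, .
\end{equation}
The reflection $\rho$ can therefore be turned into the antipodal map by rotating in either direction. The two paths differ by the generator of $\pi_1SO(3)$.

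\subsubsection{The Pieces}
Set
\begin{equation}
T=(D^3\times\dR)/\big((y,t)\sim(\rho y,t+1)\big)\, ,\qquad E=\partial T\, ,\qquad N=(S^2\times D^2)/\pm1\, ,
\end{equation}
where $D^2\subset\dC$ is the unit disk and $-1$ acts by $(y,w)\mapsto(-y,-w)$. Thus $E$ is the nonorientable $S^2$-bundle over the circle, and $N$ is a tubular neighborhood of $\RP^2\subset\RP^4$.

Let $B$ be the complement of $k\geq 1$ disjoint open balls in $S^3$. Suppose that $\rho_B$ is an orientation reversing involution of $B$ which preserves every boundary sphere. Suppose also that each of these spheres is identified with $S^2$ so that $\rho_B$ becomes $\rho$. The boundary of the mapping torus
\begin{equation}
Q=(B\times\dR)/\big((x,t)\sim(\rho_Bx,t+1)\big)
\end{equation}
then consists of $k$ copies of $E$.

\subsubsection{The Gluing Maps}
By \eqref{e:two_paths}, for either sign the formula
\begin{equation}\label{e:gluing_maps}
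f_\pm:E\to\partial N\, ,\qquad f_\pm[y,t]=\big[R_{\pm\pi t}\,y,\ e^{i\pi t}\big]
\end{equation}
defines a diffeomorphism. The two maps differ by the Gluck twist:
\begin{equation}\label{e:gluck}
f_+=f_-\circ\tau\, ,\qquad \tau[y,t]=[R_{2\pi t}\,y,t]\, .
\end{equation}
For $\eps=(\eps_1,\ldots,\eps_k)\in\{\pm1\}^k$ we attach a copy of $N$ to the $i$-th boundary component of $Q$ by $f_{\eps_i}$, and we call the result
\begin{equation}\label{e:M}
M(\eps)=Q\cup_{f_{\eps_1}}N\cup\cdots\cup_{f_{\eps_k}}N\, .
\end{equation}
Each copy of $N$ will contribute $+1$ or $-1$ to the $\Pin^+$ bordism class, according to the gluing map. The smooth structure remembers the sum modulo $16$, up to sign. The homeomorphism type remembers it only modulo $8$.

\subsection{Geometric Outline}

The metric on $N$ comes from a unit $2$-sphere fibered over a hemisphere of very large radius. Over such a base the action of $\dZ/2$ on the fibers can be twisted slowly from $-I$ to $\rho$, along either path in \eqref{e:two_paths}. The twisting costs less curvature than the base provides. After a small perturbation the boundary is strictly convex, but only by a tiny amount.

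We therefore need a Ricci positive metric on $B$ whose boundary spheres are round and, at unit size, arbitrarily close to totally geodesic. It is obtained from the boundary of a thin convex body with $k$ vertices. The cross section of the cone at a vertex has curvature at least $1$ and very small area. Along a long conical neck we deform it, keeping its area fixed, into a round sphere. That sphere is then very small, so the neck ends as a very narrow cone.

Finally, a slight warping makes the Ricci curvature of $Q$ positive in the circle direction. This works for any length of the circle, so we can match the long circle required by $N$.

\section{Construction for Theorem \ref{t:main}}\label{s:construction}

The construction has three steps. In this section we state one proposition for each step and deduce Theorem \ref{t:main}. The standard tools that we use are collected in Section \ref{s:prelim}, and the propositions are proved in Sections \ref{s:step1}--\ref{s:step3}.

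Second fundamental forms of boundaries are taken with respect to the outward unit normal, so that a Euclidean ball has $\II>0$. We write $\II\geq c$ when all principal curvatures are at least $c$.

\subsection{Step 1: The Model Space}

The first step provides the space into which all the other pieces are glued. It is a three dimensional, equivariant relative of Perelman's docking station \cite{Perelman}. A version with two holes exchanged by an involution appears in \cite{WuYan}.

\begin{proposition}[Step 1: The Model Space]\label{p:step1}
Let $k\geq1$ and $\delta>0$. There is a metric $h$ on the complement $B$ of $k$ disjoint open balls in $S^3$ such that:
\begin{enumerate}
\item $\Ric_h>0$.
\item Every boundary component is a unit round sphere with $\II\geq-\delta$.
\item There is an orientation reversing isometric involution $\rho_B$ which preserves every boundary component and acts on it as a reflection.
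\item If $k\geq4$ is even, there is also a free orientation reversing isometric involution $\sigma_B$ which preserves exactly two boundary components.
\end{enumerate}
\end{proposition}

Part (4) is needed only for Theorem \ref{t:realization}.

\subsection{Step 2: Twisting the Action}

The second step says that positive Ricci curvature is compatible with both gluing maps in \eqref{e:gluing_maps}. It takes the place of the twisting neck of \cite{BNS}.

\begin{proposition}[Step 2: Twisting the Action]\label{p:step2}
There are constants $\ell,\delta_0>0$ and metrics $g_+$ and $g_-$ on $N$ such that, for both signs:
\begin{enumerate}
\item $\Ric_{g_\pm}>0$, and $\II\geq\delta_0$ on $\partial N$.
\item $f_\pm^*\big(g_\pm|_{\partial N}\big)=g_{S^2}+\ell^2dt^2$, where $g_{S^2}$ is the unit round metric.
\end{enumerate}
\end{proposition}

\subsection{Step 3: Identifying the Smooth Structure}

A closed nonorientable $4$-manifold $X$ with $\pi_1=\dZ/2$ and $w_2=0$ has a bordism invariant $e(X)\in\dZ/16$, defined up to sign. We recall it in Section \ref{ss:pin}.

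\begin{proposition}[Step 3: The Invariants]\label{p:step3}
Let $B$, $\rho_B$ and the boundary identifications be as in Section \ref{ss:topology}. There are signs $c_1,\ldots,c_k\in\{\pm1\}$ such that for every $\eps\in\{\pm1\}^k$:
\begin{enumerate}
\item $M(\eps)$ is nonorientable, with $\pi_1=\dZ/2$, $w_2=0$ and $\chi=k$.
\item $e(M(\eps))=\pm\sum_i c_i\eps_i$ in $\dZ/16$.
\item The universal cover of $M(\eps)$ is diffeomorphic to $\#_{k-1}(S^2\times S^2)$.
\end{enumerate}
\end{proposition}

\subsection{Finishing the Proof of Theorem \ref{t:main}}\label{ss:finish}
\mbox{}

\smallskip
\noindent{\bf Constructing the metrics.} Fix $k\geq1$. Take $\ell$ and $\delta_0$ from Proposition \ref{p:step2}, and then take $(B,h,\rho_B)$ from Proposition \ref{p:step1} with $\delta=\delta_0/2$. Identify each boundary sphere isometrically with $S^2$ so that $\rho_B$ becomes $\rho$.

Lemma \ref{l:circle} gives a $\rho_B$-invariant function $\varphi$ for which $h+\ell^2\varphi^2dt^2$ descends to a metric on $Q$ with $\Ric>0$. Every boundary component of $Q$ is isometric to $(E,g_{S^2}+\ell^2dt^2)$ and satisfies $\II\geq-\delta_0/2$.

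Give the $i$-th copy of $N$ the metric $g_{\eps_i}$. Then all gluing maps in \eqref{e:M} are isometries, and along each gluing the two second fundamental forms add up to at least $\delta_0/2$. By Lemma \ref{l:gluing}, $M(\eps)$ has a metric with $\Ric>0$.

The sums $\sum_ic_i\eps_i$ take all the values $-k,-k+2,\ldots,k$. Proposition \ref{p:step3} therefore yields the following.

\begin{proposition}\label{p:family}
For all integers $k\geq1$ and $m$ with $|m|\leq k$ and $m\equiv k \pmod 2$, there is a closed nonorientable $4$-manifold $M_{k,m}$ with
\[
\Ric>0\, ,\qquad \pi_1=\dZ/2\, ,\qquad w_2=0\, ,\qquad \chi=k\, ,\qquad e=\pm m\, .
\]
Its universal cover is diffeomorphic to $\#_{k-1}(S^2\times S^2)$.
\end{proposition}

\noindent{\bf Choosing the pair.} For $k\geq5$ set
\[
(M,M')=\begin{cases}(M_{k,5},\,M_{k,3})&\text{if $k$ is odd,}\\ (M_{k,6},\,M_{k,2})&\text{if $k$ is even.}\end{cases}
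\]
We have $5\equiv-3$ and $6\equiv-2$ modulo $8$, so $M$ and $M'$ are homeomorphic by Theorem \ref{t:classification}. On the other hand $5\not\equiv\pm3$ and $6\not\equiv\pm2$ modulo $16$. Since $e$ is an invariant of the stable diffeomorphism type, $M$ and $M'$ are not stably diffeomorphic. This proves Theorem \ref{t:main}. \qed

\smallskip
Corollary \ref{c:involutions} follows by taking the two deck transformations, because free involutions of a simply connected manifold are topologically or smoothly conjugate exactly when their quotients are homeomorphic or diffeomorphic, respectively.

For the remark after Theorem \ref{t:main}, note that $M_{5,5}$ and $M_{5,3}$ differ in one sign $\eps_i$. Note also that $\RP^4\#\,\#_j(S^2\times S^2)$ has $\chi=2j+1$ and $e=\pm1$. For $j\geq3$ it is therefore homeomorphic but not diffeomorphic to $M_{2j+1,7}$.

\section{Preliminaries}\label{s:prelim}

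\subsection{Gluing}

The following is due to Perelman \cite[Section 4]{Perelman}. See \cite{ReiserWraith} for a detailed proof and \cite[Section 3]{WuYan} for the equivariant statement.

\begin{lemma}[Perelman]\label{l:gluing}
Let two compact Riemannian manifolds with $\Ric>0$ be glued along an isometry between unions of boundary components. Assume that the sum of the two second fundamental forms is positive definite. Then the glued manifold has a smooth metric with $\Ric>0$ which agrees with the given ones outside an arbitrarily small neighborhood of the gluing locus. If a finite group acts isometrically on both pieces, compatibly with the gluing, the new metric can be taken invariant.
\end{lemma}

We will also make boundaries strictly convex in the usual way.

\begin{lemma}\label{l:convex}
If $(Y,g)$ is compact with $\Ric>0$ and totally geodesic boundary, then $Y$ has a metric with $\Ric>0$, the same boundary metric, and $\II>0$.
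\end{lemma}

\begin{proof}
Choose a smooth function $v$ with $v=0$ and $\partial_\nu v=1$ on $\partial Y$. For small $\kappa>0$ the metric $e^{2\kappa v}g$ has $\Ric>0$, and all principal curvatures of its boundary equal $\kappa$.
\end{proof}

\subsection{Warped Products with a Line}

\begin{lemma}\label{l:circle}
Let $(B,h)$ be compact and connected, with $\Ric>0$ and with nonempty boundary satisfying $\II\geq-\delta$, where $\delta>0$. There is a positive function $\varphi$, equal to $1$ on $\partial B$ and invariant under all isometries of $B$, with the following property. For every $\ell>0$ the metric $h+\ell^2\varphi^2dt^2$ on $B\times\dR$ has $\Ric>0$ and $\II\geq-\delta$.
\end{lemma}

\begin{proof}
Solve $\Delta u=-1$ with $u=0$ on $\partial B$. The solution is unique, hence invariant. Put $\varphi=1+\kappa u$ with $\kappa>0$. The Ricci tensor of the warped product has no mixed terms. It equals $\Ric_h-\varphi^{-1}\nabla^2\varphi$ on $TB$, and it equals $-\Delta\varphi/\varphi=\kappa/\varphi$ on the unit vector in the direction $\partial_t$. The principal curvatures of the boundary are those of $\partial B$ together with $\kappa\,\partial_\nu u$. None of these quantities depends on $\ell$, and any sufficiently small $\kappa$ works.
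\end{proof}

\subsection{Pin Structures and Classification}\label{ss:pin}

All $\Pin^\pm$ structures are on the tangent bundle. We use the following facts from \cite{KirbyTaylor}.
\begin{itemize}
\item A manifold $X$ has a $\Pin^+$ structure if and only if $w_2=0$, and a $\Pin^-$ structure if and only if $w_2=w_1^2$. In either case $H^1(X;\dZ/2)$ acts simply transitively on the set of structures.
\item Acting by $w_1$ changes the sign of the bordism class.
\item $\Omega_4^{\Pin^+}\cong\dZ/16$, and the two $\Pin^+$ structures on $\RP^4$ represent $+1$ and $-1$.
\end{itemize}

Now let $X$ be a closed smooth nonorientable $4$-manifold with $\pi_1(X)=\dZ/2$. The kernel of $H^2(X;\dZ/2)\to H^2(\widetilde X;\dZ/2)$ has order two and is generated by $w_1^2$. So $\widetilde X$ is spin if and only if $w_2(X)=0$ or $w_2(X)=w_1^2$. We say that $X$ is of \emph{type $+$} in the first case and of \emph{type $-$} in the second.

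A manifold of type $+$ has exactly two $\Pin^+$ structures, and they differ by $w_1$. Their bordism classes define $e(X)\in\dZ/16$ up to sign. This is a diffeomorphism invariant, and it is unchanged by connected sum with $S^2\times S^2$.

The classification below is the part of \cite{HKT} which concerns smooth manifolds with spin universal cover. For the stable statements see also \cite{Kreck}.

\begin{theorem}[Hambleton--Kreck--Teichner]\label{t:classification}
Let $X$ and $X'$ be closed smooth nonorientable $4$-manifolds with fundamental group $\dZ/2$.
\begin{enumerate}
\item Suppose both are of type $+$. They are homeomorphic if and only if $\chi(X)=\chi(X')$ and $e(X)\equiv\pm e(X')\pmod 8$. They are stably diffeomorphic if and only if $e(X)=\pm e(X')$ in $\dZ/16$.
\item If $X$ is of type $+$, then $\chi(X)\equiv e(X)\pmod2$ and $\chi(X)\geq\max\{1,\mathrm{dist}(e(X),8\dZ)\}$.
\item Suppose both are of type $-$. Then they are stably diffeomorphic, and their Euler characteristics are even and positive. They are homeomorphic if and only if $\chi(X)=\chi(X')$.
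\end{enumerate}
\end{theorem}

Part (2) is read off from the list of homeomorphism types in \cite{HKT}. Theorem \ref{t:main} uses only the homeomorphism criterion in part (1).

\section{Step 1: The Model Space}\label{s:step1}

This section proves Proposition \ref{p:step1}. We may assume that $\delta<1/2$.

It is enough to treat $k\geq3$. For $k=1,2$ we start from $k=3$ and close the extra holes with caps of the round $3$-sphere of radius $2$ whose boundary has radius $1$. These caps have $\II=\sqrt3/2>\delta$ and are invariant under reflections, so Lemma \ref{l:gluing} applies equivariantly.

We build a convex hypersurface with $k$ conical points in Section \ref{ss:body}. We connect its cross sections to round spheres in Sections \ref{ss:path} and \ref{ss:neck}, and we assemble the pieces in Section \ref{ss:assemble}.

\subsection{A Thin Convex Body}\label{ss:body}

Write the points of $\dR^4=\dC\times\dC$ as $(x,y)$. Let $\omega=e^{2\pi i/k}$, and put $p_j=(\omega^j,0)$ for $j\in\dZ/k$. For each $j$ define real coordinates $a_j,b_j$ by $x=\omega^j(a_j+ib_j)$. Fix $0<c<\tan(\pi/k)$. For a large parameter $\Lambda$ set
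\[
F_j=a_j-1+\sqrt{c^2b_j^2+\Lambda^2|y|^2}\, .
\]
The function $F_j$ is convex, and it is smooth away from the line $\dR p_j$. The set $C_j=\{F_j\leq0\}$ is a convex cone with vertex $p_j$.

For $j'\neq j$ and $\theta=2\pi(j-j')/k$ we have
\[
F_{j'}(p_j)=\cos\theta+c\,|\sin\theta|-1<0
\]
by the choice of $c$. Fix $\xi\in(0,1)$ such that $F_{j'}(p_j)<-\xi$ whenever $j'\neq j$. Choose a smooth convex function $\mu:\dR\to[0,\infty)$ which vanishes on $(-\infty,-\xi]$ and has $\mu'>0$ on $(-\xi,\infty)$. Define
\[
C=\Big\{\,\sum_j\mu(F_j)\leq\mu(0)\Big\}\, .
\]
This is a closed convex set. It is contained in $\bigcap_jC_j$ and is therefore compact. The origin is an interior point, since $F_j(0)=-1$. Near $p_j$ only the $j$-th summand is nonzero, so $C$ coincides with $C_j$ there.

We claim that $\partial C$ is smooth away from the points $p_j$. The $j$-th summand can fail to be smooth only at points $sp_j$ with $s\geq1-\xi$. For $s>1$ such a point lies outside $C$. For $s<1$ it lies in the open segment from the origin to $p_j$, hence in the interior of $C$. So $\sum_j\mu(F_j)$ is smooth near every point of $\partial C$ other than the $p_j$. Its gradient does not vanish there, because it is convex and takes a smaller value at the origin. This proves the claim.

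The body $C$ is invariant under the finite group $G\subset O(4)$ generated by
\[
(x,y)\mapsto(\omega x,y)\, ,\quad(\bar x,y)\, ,\quad(x,-y)\, ,\quad(x,\bar y)\, .
\]

Now transfer $C$ to the unit sphere $S^4$ by the central projection
\[
\Pi(v)=\frac{(v,1)}{\sqrt{1+|v|^2}}\, .
\]
This map sends lines to great circles, and it intertwines $G$ with a group of isometries. So $\Pi(C)$ is convex. By the Gauss equation the smooth part of $\Sigma=\Pi(\partial C)$ has sectional curvature at least $1$.

Near $\Pi(p_j)$ the hypersurface $\Sigma$ is a union of geodesics issuing from this point. In terms of the distance $r$ from $\Pi(p_j)$ its metric is thus
\begin{equation}\label{e:cone}
dr^2+\sin^2r\;g_L\, ,\qquad 0<r\leq2r_0\, ,
\end{equation}
for some small $r_0>0$. Here $(L,g_L)$ is the intersection of the tangent cone of $\Sigma$ with the unit sphere $S^3\subset T_{\Pi(p_j)}S^4$. By symmetry it does not depend on $j$.

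\begin{lemma}\label{l:link}
The surface $(L,g_L)$ is a smooth $2$-sphere of revolution with an equatorial reflection symmetry. Its Gauss curvature is at least $1$, and its area tends to $0$ as $\Lambda\to\infty$.
\end{lemma}

\begin{proof}
At $p_0$ the pullback of the spherical metric is $\frac14da_0^2+\frac12(db_0^2+|dy|^2)$. So
\[
\alpha=\frac{1-a_0}{2}\, ,\qquad\beta=\frac{b_0}{\sqrt2}\, ,\qquad\zeta=\frac{y}{\sqrt2}
\]
are orthonormal coordinates on the tangent space. In these coordinates the tangent cone meets the hyperplane $\{\alpha=1\}$ in the spheroid
\[
c^2\beta^2+\Lambda^2|\zeta|^2=2\, ,
\]
and $L$ is the central projection of this spheroid to $S^3$. Hence $L$ is a smooth convex surface in $S^3$, and its curvature is at least $1$. It is invariant under $O(2)$ acting on $\zeta$ and under $\beta\mapsto-\beta$. Central projection does not increase lengths, and the Euclidean area of the spheroid is $O(\Lambda^{-1})$.
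\end{proof}

Write $4\pi a$ for the area of $L$. We now fix $\Lambda$ so large that $a\leq\delta^2$.

\subsection{Rounding the Cross Section}\label{ss:path}

Let $\psi=\arg\zeta$ be the angle of revolution on $L$. Let $z\in[-1,1]$ be the rotationally invariant function for which the area form is $a\,dz\wedge d\psi$. Regarding $z$ as the height and $\psi$ as the longitude identifies $L$ smoothly with $S^2$, equivariantly for the group $O(2)\times\dZ/2$ of Lemma \ref{l:link}. In these coordinates
\begin{equation}\label{e:revolution}
g_L=a\Big(\frac{dz^2}{f(z)}+f(z)\,d\psi^2\Big)\, .
\end{equation}
The function $f$ is smooth and even on $[-1,1]$, positive in the interior, and satisfies $f(\pm1)=0$ and $f'(\pm1)=\mp2$.

Conversely, every function with these properties defines a smooth invariant metric on $S^2$ by \eqref{e:revolution}. Indeed, write $f=f_0+qf_0^2$ with $f_0=1-z^2$ and $q$ smooth. The expression in parentheses is then
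\[
g_{S^2}+q\,(f_0\,d\psi)^2-\frac{q}{1+qf_0}\,dz^2\, ,
\]
and $f_0\,d\psi$ is a smooth $1$-form on $S^2$. The area form of \eqref{e:revolution} does not depend on $f$. Its Gauss curvature is $-f''/(2a)$, which is linear in $f$.

The choice $f_0$ gives the round metric of radius $\sqrt a$, whose curvature is $1/a\geq1$. We interpolate linearly between $f_0$ and $f$, and reparametrize. This produces a smooth family $g_s$, $s\in[0,1]$, of $O(2)\times\dZ/2$-invariant metrics such that
\begin{equation}\label{e:path}
\begin{gathered}
g_s=a\,g_{S^2}\ \text{ for $s$ near }0\, ,\qquad g_s=g_L\ \text{ for $s$ near }1\, ,\\
K_{g_s}\geq1\, ,\qquad dv_{g_s}\text{ is independent of }s\, .
\end{gathered}
\end{equation}

\subsection{The Neck}\label{ss:neck}

Next we spread the family \eqref{e:path} over a long cone. This is the neck of Colding and Naber \cite{ColdingNaber}, as used in \cite{BNS}. We give the short proof because we need to control the slope.

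\begin{lemma}\label{l:neck}
For every $\lambda\in(0,1)$ there are $R>1$ and a function $w:[1,R]\to(0,\infty)$ with $\lambda<w'<1$ such that
\[
dr^2+w(r)^2g_{s(r)}\, ,\qquad s(r)=\frac{\log r}{\log R}\, ,
\]
has $\Ric>0$ on $[1,R]\times S^2$.
\end{lemma}

\begin{proof}
Put $\eta=(1-\lambda)/3$, let $J=\log R>1$, and define $w(r)=r\big(1-\eta-\eta s(r)\big)$. Then
\[
\frac r3\leq w\leq r\, ,\qquad\lambda<w'<1-\eta\, ,\qquad w''=-\frac{\eta}{Jr}\, .
\]
The shape operator of a slice $\{r\}\times S^2$ is $\frac{w'}{w}I+S$, where $S=\frac12g_s^{-1}\partial_rg_s$. The endomorphism $S$ is trace free because the area form is constant. With norms and derivatives taken with respect to $g_s$,
\[
|S|+|\nabla S|+r\,|\partial_rS|\leq\frac{C}{Jr}\, .
\]
Here and below $C$ depends only on the family $g_s$.

Let $X$ be a unit vector tangent to a slice. The Gauss, Codazzi and Riccati equations give
\begin{align*}
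\Ric(\partial_r,\partial_r)&=-2\frac{w''}{w}-\mathrm{tr}\,S^2\ \geq\ \frac1{r^2}\Big(\frac{2\eta}{J}-\frac{C}{J^2}\Big)\, ,\\
|\Ric(\partial_r,X)|&=|(\mathrm{div}\,S)(X)|\ \leq\ \frac{C}{Jr^2}\, ,\\
\Ric(X,X)&=\frac{K_{g_s}-(w')^2-ww''}{w^2}-\Big\langle\Big(\partial_rS+2\frac{w'}{w}S\Big)X,X\Big\rangle\ \geq\ \frac1{r^2}\Big(\eta-\frac CJ\Big)\, .
\end{align*}
For large $J$ both diagonal terms are positive, and their product is at least $\eta^2/(Jr^4)$. The square of the mixed term is at most $C^2/(J^2r^4)$. So $\Ric>0$ once $J$ is large enough.
\end{proof}

\subsection{Finishing the Proof of Proposition \ref{p:step1}}\label{ss:assemble}

Remove from $\Sigma$ the $k$ disjoint conical neighborhoods $\{r<r_0\}$ of \eqref{e:cone}. What remains is a smooth compact $G$-invariant manifold $\Sigma_0$ with $\Ric\geq2$. Each boundary component has the metric $\sin^2r_0\;g_L$ and principal curvatures $-\cot r_0$.

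Apply Lemma \ref{l:neck} with $\lambda=\cos r_0$, and multiply all lengths in the neck by $\sin r_0/w(R)$. The end $\{r=R\}$ of the neck then has the metric $\sin^2r_0\;g_L$, and its principal curvatures are
\[
\frac{w'(R)}{\sin r_0}>\cot r_0\, .
\]
The stabilizer of $p_0$ in $G$ acts on $L$ through $O(2)\times\dZ/2$, which preserves the neck. We can therefore attach a copy of the neck to each boundary component of $\Sigma_0$ in a $G$-equivariant way. Lemma \ref{l:gluing} smooths the result to a $G$-invariant metric with $\Ric>0$ on a manifold $B$.

Capping off $\partial B$ with balls gives a manifold homeomorphic to $\partial C$, hence diffeomorphic to $S^3$. This proves (1).

The boundary components of $B$ are the ends $\{r=1\}$ of the necks. They are round spheres, all of the same radius. After rescaling the metric so that this radius is $1$, their principal curvatures are
\[
-w'(1)\sqrt a\geq-\delta\, .
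\]
This proves (2).

The reflection $(x,y)\mapsto(x,\bar y)$ fixes every $p_j$ and acts on $L$ by $\psi\mapsto-\psi$. It induces the involution $\rho_B$ of (3).

Finally, let $k$ be even and consider $(x,y)\mapsto(\bar x,-y)$. This map reverses orientation. Its fixed set is the line $\dR p_0$, which meets $\partial C$ only at $p_0$ and $p_{k/2}$. So it acts freely on $\Sigma_0$. On the necks at these two points it acts by $(z,\psi)\mapsto(-z,\psi+\pi)$, which is the antipodal map. It exchanges the other necks in pairs. It therefore induces the involution $\sigma_B$ of (4). \qed

\section{Step 2: Twisting the Action}\label{s:step2}

We now prove Proposition \ref{p:step2}. The metrics are connection metrics with small fibers, a standard source of positive Ricci curvature \cite{Nash}. The connection is chosen so that it carries out the twisting.

Identify $D^2$, equivariantly for rotations, with the unit hemisphere
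\[
\gamma=du^2+\sin^2u\;d\theta^2\, ,\qquad0\leq u\leq\pi/2\, .
\]
Let $Z$ be the Killing field on $S^2$ which generates the rotations $R_\theta$. Fix a smooth function $\vartheta(u)$ equal to $0$ near $u=0$ and to $1$ near $u=\pi/2$. For $A>0$ consider the following metrics on $S^2\times D^2$:
\begin{equation}\label{e:connection}
G_\pm=A^2\gamma+\big|\,dy\mp\vartheta(u)\,Z(y)\,d\theta\,\big|^2_{g_{S^2}}\, .
\end{equation}
They are smooth. They are invariant under $(y,\theta)\mapsto(-y,\theta+\pi)$, because the antipodal map preserves $Z$. Hence they descend to $N$.

\subsection{The Ricci Curvature}

The projection onto $(D^2,A^2\gamma)$ is a Riemannian submersion whose fibers are totally geodesic unit spheres. The curvature of the connection is $\mp\vartheta'(u)\,du\wedge d\theta\otimes Z$, which does not depend on $A$. In an orthonormal frame the integrability tensor is therefore $O(A^{-2})$, and its divergence is $O(A^{-3})$.

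Let $U$ be a unit vertical vector and $X$ a unit horizontal vector. O'Neill's formulas \cite[Proposition 9.36]{Besse} give
\[
\Ric(U,U)\geq1\, ,\qquad\Ric(X,X)\geq A^{-2}-CA^{-4}\, ,\qquad|\Ric(X,U)|\leq CA^{-3}\, .
\]
We fix $A$ so large that $G_+$ and $G_-$ both have $\Ric>0$.

\subsection{The Boundary}

Near $u=\pi/2$ we have $\vartheta=1$. There we make the local change of coordinates $y=R_{\pm\theta}\,y'$. It gives $dy\mp Z(y)\,d\theta=R_{\pm\theta}\,dy'$, so that
\[
G_\pm=A^2\gamma+|dy'|^2_{g_{S^2}}\, .
\]
Thus $\partial N$ is totally geodesic. For $\theta=\pi t$ this change of coordinates is exactly the map $f_\pm$ of \eqref{e:gluing_maps}. Hence
\[
f_\pm^*\big(G_\pm|_{\partial N}\big)=g_{S^2}+\ell^2dt^2\, ,\qquad\ell=\pi A\, .
\]
Applying Lemma \ref{l:convex} to $(N,G_+)$ and $(N,G_-)$ gives the metrics $g_\pm$ and the constant $\delta_0$. \qed

\section{Step 3: Identifying the Smooth Structure}\label{s:step3}

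This section proves Proposition \ref{p:step3}. The computation amounts to the additivity of the bordism class under circle sums, compare \cite{HKT}. We include it in order to track the role of the gluing maps.

\subsection{The Effect of the Gluck Twist}

Put $P_\pm=T\cup_{f_\pm}N$. The decomposition $S^4=(D^3\times S^1)\cup(S^2\times D^2)$ descends to
\[
\RP^4=\big((D^3\times S^1)/\pm1\big)\cup N\, .
\]
Formula \eqref{e:gluing_maps} extends to a diffeomorphism from $T$ to $(D^3\times S^1)/\pm1$. So $P_+$ and $P_-$ are both diffeomorphic to $\RP^4$, and the core circle of $T$ generates the fundamental group. In particular each of the two $\Pin^+$ structures $\mathfrak s$ on $T$ extends uniquely to $P_\pm$. Let $[P_\pm,\mathfrak s]\in\{\pm1\}\subset\dZ/16$ be the resulting bordism class.

\begin{lemma}\label{l:sign}
$[P_+,\mathfrak s]=-[P_-,\mathfrak s]$.
\end{lemma}

\begin{proof}
The Gluck twist $\tau$ extends to $T$ by the formula in \eqref{e:gluck}. Together with the identity of $N$ it defines a diffeomorphism $P_+\to P_-$. Hence $[P_+,\mathfrak s]=[P_-,\tau_*\mathfrak s]$.

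Along the core circle, the tangent bundle of $T$ is obtained from $[0,1]\times\dR^4$ by gluing the ends with $\rho\oplus1$. The two $\Pin^+$ structures correspond to the two lifts of this matrix to $\Pin^+(4)$. The map $\tau$ fixes the core pointwise, and its differential there is the loop $t\mapsto R_{2\pi t}\oplus1$. The lift of this loop which starts at $1$ ends at $-1$. So $\tau$ exchanges the two lifts, and $\tau_*\mathfrak s\neq\mathfrak s$.

Thus $\mathfrak s$ and $\tau_*\mathfrak s$ extend to the two different $\Pin^+$ structures on $P_-\cong\RP^4$. These represent opposite classes.
\end{proof}

\subsection{The Bordism Class}

Fill the boundary components of $Q$ with copies $T_1,\ldots,T_k$ of $T$. The result $\widehat Q$ is the mapping torus of an orientation reversing diffeomorphism of $S^3$. By Cerf's theorem \cite{Cerf} this diffeomorphism is isotopic to a reflection. So $\widehat Q$ bounds a $D^4$-bundle over the circle. That bundle has $w_2=0$. We fix a $\Pin^+$ structure on it and restrict to the boundary, so that $[\widehat Q]=0$.

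Form a compact $5$-manifold $V$ from
\[
\big(\widehat Q\sqcup P_{\eps_1}\sqcup\cdots\sqcup P_{\eps_k}\big)\times[0,1]
\]
by identifying, for each $i$, the set $T_i\times\{1\}$ with $T\times\{1\}\subset P_{\eps_i}\times\{1\}$, and smoothing corners. Then $V$ is a bordism from $\widehat Q\sqcup P_{\eps_1}\sqcup\cdots\sqcup P_{\eps_k}$ to $M(\eps)$.

Every $\Pin^+$ structure on $T$ extends to $P_\pm$, so the structure on $\widehat Q\times[0,1]$ extends over $V$. In particular $w_2(M(\eps))=0$. The structure induced on $T\times\{0\}\subset P_{\eps_i}\times\{0\}$ is some $\mathfrak s_i$. It is determined by the structure of $\widehat Q$ on $T_i$, and so it does not depend on $\eps$.

Put $c_i=[P_+,\mathfrak s_i]\in\{\pm1\}$. By Lemma \ref{l:sign}, up to an overall sign,
\[
[M(\eps)]=[\widehat Q]+\sum_i[P_{\eps_i},\mathfrak s_i]=\sum_ic_i\eps_i\, .
\]

\subsection{Finishing the Proof of Proposition \ref{p:step3}}

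Since $B$ is simply connected, $\pi_1(Q)=\dZ$, and every boundary component of $Q$ carries a generator. The map $\pi_1(\partial N)\to\pi_1(N)$ is the surjection $\dZ\to\dZ/2$. Van Kampen's theorem gives $\pi_1(M(\eps))=\dZ/2$. The manifold $M(\eps)$ is nonorientable because $Q$ is. We have $\chi(Q)=\chi(E)=0$ and $\chi(N)=1$, so $\chi(M(\eps))=k$. Together with the previous subsection this proves (1) and (2).

Because $\rho_B$ is an involution, the universal cover of $M(\eps)$ is the union of $B\times S^1$ and $k$ copies of $S^2\times D^2$. It is thus obtained from $S^3\times S^1$ by surgery on $k$ circles of the form $\{x\}\times S^1$. The first surgery yields $S^4$ for either framing, since the Gluck twist extends over $D^3\times S^1$. Each further surgery is performed on a null homotopic circle, so it adds an $S^2$-bundle over $S^2$ as a connected summand. The cover is spin, since $w_2(M(\eps))=0$. Hence all these bundles are trivial, which proves (3). \qed

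\section{Realization of Homeomorphism and Stable Diffeomorphism Types}\label{s:realization}

We close with the proof of Theorem \ref{t:realization}. By Section \ref{ss:pin}, the manifold $X$ is of type $+$ or of type $-$.

\subsection{Type $+$}

Let $k=\chi(X)$ and $m=\mathrm{dist}(e(X),8\dZ)$. By Theorem \ref{t:classification}(2) we have $k\geq1$, $m\leq k$ and $m\equiv k\pmod2$. So Proposition \ref{p:family} provides $M_{k,m}$, and this manifold is homeomorphic to $X$ by Theorem \ref{t:classification}(1).

Next let $m'=\mathrm{dist}(e(X),16\dZ)\leq8$. For every $k'\geq8$ with the parity of $k$, the manifold $M_{k',m'}$ is stably diffeomorphic to $X$. If $k\geq8$ we may take $k'=k$, and then $M_{k,m'}$ is also homeomorphic to $X$.

\subsection{Type $-$}

By Theorem \ref{t:classification}(3) it suffices to find, for every $j\geq0$, a manifold of type $-$ with $\Ric>0$ and $\chi=2j+2$. For $j=0$ we take $\RP^2\times S^2$.

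For $j\geq1$ we use a construction in the spirit of \cite{ShaYang91}. Let $Y$ be the unit round $S^2$ or $\RP^2$, and let $D^2$ be the unit hemisphere. By Lemma \ref{l:convex} both products $Y\times D^2$ have metrics with $\Ric>0$, boundary metric $g_Y+d\theta^2$ and $\II\geq\delta_1$, for some $\delta_1>0$.

Apply Proposition \ref{p:step1} with $k=2j+2$ and $\delta=\delta_1/2$, and let $B'=B/\sigma_B$. This is a nonorientable $3$-manifold with $\pi_1=\dZ/2$. Its boundary consists of two unit round copies of $\RP^2$ and $j$ unit round copies of $S^2$. By Lemma \ref{l:circle}, $B'\times S^1$ has a metric with $\Ric>0$, with boundary metrics $g_Y+d\theta^2$ and with $\II\geq-\delta_1/2$.

Fill each boundary component $Y\times S^1$ with $Y\times D^2$, using the identity as the gluing map. By Lemma \ref{l:gluing} the resulting closed manifold has a metric with $\Ric>0$. It is nonorientable, its fundamental group is $\dZ/2$, and its Euler characteristic is $2+2j$.

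Finally, every $3$-manifold satisfies $w_2=w_1^2$, so $B'$ has a $\Pin^-$ structure. Its product with the bounding spin structure of $S^1$ extends over each $Y\times D^2$. The closed manifold is therefore of type $-$. This completes the proof of Theorem \ref{t:realization}. \qed

\end{document}
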